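\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}

\title[Zeros and heights of holonomic sequences]{Zeros and heights of holonomic sequences attached to Laurent polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

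\begin{abstract}
Let $\Phi$ be a nondegenerate Laurent polynomial in one variable with algebraic coefficients, and let $\cR_\Phi$ be the minimal recurrence satisfied by the constant terms of its powers. We prove that every nonzero solution of $\cR_\Phi$ has finitely many zeros, whatever its initial values. More precisely, if $r$ is the order of $\cR_\Phi$, then $r$ consecutive terms of an algebraic solution, starting at a large index $n$, satisfy no linear relation of logarithmic height less than $cn$. For the constant terms themselves, in any number of variables, we prove the same bound for linear relations among homogeneous polynomial expressions. This gives cases of Rubel's problem and of the $\liminf$ height gap conjecture of Bell, Hu and Satriano.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the vanishing of the terms of a holonomic sequence. A sequence $u$ of complex numbers is \emph{holonomic} if, for all large $n$,
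\begin{equation}\label{eq_rec}
p_r(n)u(n+r)+\cdots+p_1(n)u(n+1)+p_0(n)u(n)=0,
\end{equation}
where the $p_i$ are polynomials and $p_0p_r\neq0$. The integer $r$ is the \emph{order} of the recurrence. We identify two solutions that agree for all large $n$. When the $p_i$ are constant, the Skolem--Mahler--Lech theorem says that the zeros of $u$ form a finite union of arithmetic progressions, up to a finite set. Rubel \cite[Problem 16]{Rubel} asked whether this remains true for all holonomic sequences.

The difficulty can already be seen on Legendre's recurrence
\begin{equation}\label{eq_legendre}
(n+1)u(n+1)=(2n+1)\beta\,u(n)-n\,u(n-1),
\end{equation}
say with $\beta=1/3$. The characteristic roots $(1\pm2\sqrt{-2})/3$ have the same modulus, so that the real solutions oscillate. Moreover, every prime divides infinitely many values of the two extreme coefficients, so that Skolem's $p$-adic interpolation is not available.

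Rubel's problem is an instance of the dynamical Mordell--Lang problem for rational maps, since \eqref{eq_rec} defines a birational map of $\mathbb{A}^1\times\PP^{r-1}$ under which the points $(n,(u(n):\cdots:u(n+r-1)))$ form an orbit. Bell, Hu and Satriano proposed the following quantitative conjecture, in which $h$ is the absolute logarithmic Weil height.

\begin{conj}[\cite{BHS}]\label{conj_gap}
Let $\varphi$ be a rational self-map of a variety $X$ over $\Qb$ and let $f$ be a nonconstant rational function on $X$. If the orbit of $P\in X(\Qb)$ is well defined, avoids the indeterminacy locus of $f$ and is Zariski dense, then
\[
\liminf_{n\to\infty}\frac{h(f(\varphi^n(P)))}{\log n}>0.
\]
\end{conj}

We do not settle these problems in general. We answer Rubel's question for all the solutions of a family of recurrences of arbitrary order, which contains the example above. We also prove Conjecture~\ref{conj_gap} for the orbits given by constant terms of Laurent polynomials. The proofs use the primes at which the recurrence degenerates.

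\subsection{Main results}

We write $[F]_k$ for the coefficient of $x^k$ in a Laurent polynomial $F$, in one or several variables.

\begin{defi}[nondegenerate Laurent polynomial]
Let $\Phi\in\Qb[x,x^{-1}]$ have poles of orders $r_0\geq1$ and $r_\infty\geq1$ at $0$ and $\infty$, and let $r=r_0+r_\infty$ be its degree. We call $\Phi$ \emph{nondegenerate} if it has $r$ distinct nonzero critical values on $\C^\times$ and no quotient of two of them is a root of unity.
\end{defi}

We denote by $\cR_\Phi$ the recurrence of minimal order satisfied by $[\Phi^n]_0$. If $\Phi$ is nondegenerate of degree $r$, then $\cR_\Phi$ has order $r$ (Proposition~\ref{prop_solutions}).

\begin{theo}\label{theo_all}
Let $\Phi\in\Qb[x,x^{-1}]$ be nondegenerate of degree $r$ and let $u$ be a nonzero complex solution of $\cR_\Phi$.
\begin{enumerate}
\item The sequence $u$ has finitely many zeros.
\item Suppose that $u$ takes its values in a number field $K$. Then there is $c>0$ such that, for all large $n$ and all nonzero $t\in K^r$,
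\[
t_0u(n)+\cdots+t_{r-1}u(n+r-1)=0\quad\Longrightarrow\quad h(t_0:\cdots:t_{r-1})\geq cn.
\]
\end{enumerate}
\end{theo}

The second result needs some terminology. A sequence $a:\N\to K$ is \emph{globally bounded} if there is an integer $N\geq1$ such that, for all $j$, the number $N^{j+1}a(j)$ is an algebraic integer and the conjugates of $a(j)$ have modulus at most $N^{j+1}$. It has the \emph{Lucas property} if, for almost every prime ideal $\pp$, of residue characteristic $p$, we have $a(mp+j)\equiv a(m)a(j)\bmod\pp$ for $m\geq0$ and $0\leq j<p$. Sequences $a_1,\ldots,a_s$ are \emph{independent} if there are no polynomials $q_1,\ldots,q_s$, not all zero, such that $\sum_iq_i(n)a_i(n)=0$ for all large $n$.

\begin{theo}\label{theo_poly}
Let $K$ be a number field and let $a:\N\to K$ be either
\begin{enumerate}
\item[(a)] the sequence $[\Phi^n]_0$, with $\Phi\in K[x_1^{\pm1},\ldots,x_d^{\pm1}]$, or
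\item[(b)] a globally bounded holonomic sequence with the Lucas property.
\end{enumerate}
Suppose that $a$ does not vanish identically on any infinite arithmetic progression. Let $P_1,\ldots,P_s\in K[x][X_0,\ldots,X_k]$ be homogeneous of the same degree in $X_0,\ldots,X_k$, and suppose that the sequences
\[
u_i(n)=P_i(n,a(n),\ldots,a(n+k)),\qquad1\leq i\leq s,
\]
are independent. Then there is $c>0$ such that, for all large $n$, every nonzero $t\in K^s$ with $\sum_it_iu_i(n)=0$ satisfies $h(t_1:\cdots:t_s)\geq cn$.
\end{theo}

These statements call for some remarks.

\textbullet\quad Take $s=2$ in Theorem~\ref{theo_poly}. For large $n$ the quotient $u_1(n)/u_2(n)$ is defined and has height at least $cn$. On a dense orbit, $u_1$ and $u_2$ are dependent only if $P_1/P_2$ is a function of $x$ alone. Hence Conjecture~\ref{conj_gap} holds for the orbit defined by $a$, with $n$ in place of $\log n$ unless $f$ depends only on $x$.

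\textbullet\quad Take $s=1$. Then $h(t)=0$, so $u_1(n)\neq0$ for large $n$. Thus the orbit defined by $a$ either meets a given subvariety finitely often or eventually lies in it, as the dynamical Mordell--Lang conjecture predicts.

\textbullet\quad Let $\beta\in\Qb\setminus\cos(\pi\Q)$. Then $\Phi=\beta+\frac12\sqrt{\beta^2-1}\,(x+x^{-1})$ is nondegenerate and $\cR_\Phi$ is \eqref{eq_legendre}. Consider the corresponding Jonqui\`eres map
\[
(x,y)\longmapsto\Bigl(x+1,\ \frac{(2x+1)\beta y-x}{(x+1)y}\Bigr).
\]
By Theorem~\ref{theo_all}, the orbit $(x_n,y_n)$ of any point of $\Z_{>0}\times\PP^1(\Qb)$ satisfies $h(y_n)\geq cn$ for large $n$. Since $h(y)=O(h(x)+1)$ on a nonvertical irreducible curve over $\Qb$, this orbit meets every curve finitely often.

\textbullet\quad Homogeneity is essential to our argument. We obtain nothing about an equation $a(n)=b(n)$ between the constant terms of two unrelated Laurent polynomials.

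\subsection{Strategy of the proof}

Write $n=mp+j$, with $p$ prime and $j/p$ small. A computation with the Cartier operator shows that $(u(n),\ldots,u(n+r-1))$ is, modulo $p$ and up to a scalar, the vector of constant terms at the index $j$. This holds for every solution $u$. A linear relation at the single index $n$ therefore produces a holonomic sequence $d$ such that $d(j)$ is divisible by most of the large primes dividing $n-j$. So the numbers $d(j)/(n-j)$ have small denominators. Theorem~\ref{theo_den} shows that this is impossible.

Section~\ref{sec_def} contains the preliminaries. In Section~\ref{sec_den} we state Theorem~\ref{theo_den} and deduce from it a general criterion, Proposition~\ref{prop_criterion}. Theorem~\ref{theo_den} is proven in Section~\ref{sec_proof_den}, by means of the zero estimate of Section~\ref{sec_zero}. The solutions of $\cR_\Phi$ are described in Section~\ref{sec_sol}, and the main results are proven in Section~\ref{sec_proof}.

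\subsection{Previous results and comparison}

B\'ezivin \cite{Bez}, under an assumption on the singularities, and Methfessel \cite{Met}, in general, proved the analogue of the Skolem--Mahler--Lech theorem with the finite set replaced by a set of density zero. Bell, Burris and Yeats \cite{BBY} obtained a finite set when $p_0$ and $p_r$ are constant, by $p$-adic interpolation. Ghioca and Xie \cite{GX} proved the dynamical Mordell--Lang conjecture for skew-linear maps whose base map has degree at least two, whereas our base map is $x\mapsto x+1$. For the Legendre polynomials, Mangoubi and Weller Kadets \cite{MW} gave a subpolynomial bound for the number of those that vanish at a given nonzero point. Concerning heights, Bell, Nguyen and Zannier \cite{BNZ} obtained lower bounds of order $\log n$ for holonomic sequences on a set of positive density. Our hypotheses are more restrictive than theirs, but our bounds are linear and hold at every large index.

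The use of the Cartier operator on constant terms is well known; see Samol and van Straten \cite{SvS} and Rowland and Zeilberger \cite{RZ}. Many sequences with the Lucas property are given by Gessel \cite{Ges} and by Adamczewski, Bell and Delaygue \cite{ABD}. The idea of isolating the terms with denominator $p$ in the integral of a power of a polynomial occurs in the study of moment problems \cite{FPYZ}. Our determinant belongs to the theory of Pad\'e approximation of $G$-functions \cite{And,DGS}.

\section{Holonomic sequences and Lucas-type congruences}\label{sec_def}

Let $K$ be a number field. For each place $v$, the absolute value $|\cdot|_v$ extends one of the usual absolute values of $\Q$, and we set $\mu_v=[K_v:\Q_v]/[K:\Q]$. For a nonzero $t\in K^s$ we put
\[
|t|_v=\max_i|t_i|_v,\qquad h(t)=\sum_v\mu_v\log|t|_v.
\]
The letter $p$ always denotes the residue characteristic of the prime ideal $\pp$, or of the finite place $v$, under consideration. Congruences modulo $\pp$ take place in the local ring at $\pp$. We write $\delta=z\,d/dz$.

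\begin{defi}[reduction]\label{def_red}
Let $\mathbf u,\mathbf a:\N\to K^s$, where the components of $\mathbf a$ are globally bounded. We say that $\mathbf u$ \emph{reduces to} $\mathbf a$ if there are $\varepsilon\in(0,1)$ and a set $Z\subset\Z_{>0}$ of density zero with the following property. For every positive integer $m\notin Z$ and all but finitely many $\pp$, there is $\lambda\in K^\times$ such that
\[
\lambda\,\mathbf u(mp+j)\equiv\mathbf a(j)\bmod\pp\qquad\text{for }0\leq j\leq\varepsilon p.
\]
The finite set of exceptional $\pp$ may depend on $m$.
\end{defi}

\begin{rema}\label{rem_known}
We shall use the following published results.
\begin{enumerate}
\item A sequence is holonomic if and only if its generating series satisfies a linear differential equation with polynomial coefficients. Sums and termwise products of holonomic sequences are holonomic \cite{Sta}. The sequence $[\Phi^n]_0$ is holonomic for every Laurent polynomial $\Phi$ \cite{Lip}.
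\item The zero set of a holonomic sequence is the union of finitely many arithmetic progressions and of a set of density zero \cite{Met}.
\item The generating series of a globally bounded holonomic sequence is a $G$-function. By the theorems of Chudnovsky and Katz, its minimal differential operator has only regular singularities on $\PP^1$ \cite{And,DGS}.
\item (Shidlovskii's lemma.) Let $F_1,\ldots,F_\nu\in K[[z]]$ be linearly independent over $K(z)$, and suppose that their $K(z)$-span is stable under $\delta$. There is an integer $c_0$ such that every nonzero series $\sum_lR_lF_l$, with $R_l\in K[z]$ of degree at most $e$, vanishes at $0$ to order at most $c_0(e+1)$. The point $0$ may be singular; see \cite{BB}.
\end{enumerate}
\end{rema}

\begin{lemm}\label{lemm_cartier}
Let $\Phi\in K[x_1^{\pm1},\ldots,x_d^{\pm1}]$ have $\pp$-integral coefficients and exponents in $[-w,w]^d$. If $m\geq0$ and $0\leq jw<p$, then for all $k\in\Z^d$ we have
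\[
[\Phi^{mp+j}]_{pk}\equiv[\Phi^m]_k^{\,p}\,[\Phi^j]_0\bmod\pp.
\]
\end{lemm}

\begin{proof}
Let $\Lambda_p(F)=\sum_k[F]_{pk}x^k$ be the Cartier operator. It satisfies $\Lambda_p(F(x^p)H)=F\Lambda_p(H)$. Modulo $\pp$, we have $\Phi^{mp}\equiv F(x^p)$ with $F=\sum_k[\Phi^m]_k^{\,p}x^k$. The exponents of $\Phi^j$ lie in $(-p,p)^d$, so that $\Lambda_p(\Phi^j)=[\Phi^j]_0$. Hence $\Lambda_p(\Phi^{mp+j})\equiv[\Phi^j]_0F$.
\end{proof}

\section{Denominators and linear relations}\label{sec_den}

In Sections~\ref{sec_den}--\ref{sec_proof_den} we fix a vector $\mathbf a=(a_1,\ldots,a_s)$ of independent, globally bounded, holonomic sequences with values in $K$. For an integer $N\geq1$, we set $N_v=N$ if $v$ is Archimedean and $N_v=|N|_v^{-1}$ otherwise.

\begin{theo}\label{theo_den}
There are positive integers $N,\kappa,C,n_0$, depending only on $\mathbf a$ and $K$, such that $|a_i(j)|_v\leq N_v^{j+1}$ for all $i,j,v$ and such that the following holds. Let $n\geq n_0$ and $B\geq1$ be integers with $T:=\kappa B\leq n/2$, and let $t\in K^s$ be nonzero. For a finite place $v$, let $\gamma_v$ be the least real number $\geq1$ such that
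\[
\Bigl|\frac{t\cdot\mathbf a(j)}{n-j}\Bigr|_v\leq\gamma_v\,|t|_v\,N_v^{T}\qquad\text{for }0\leq j<T.
\]
Then
\[
\sum_{v\nmid\infty}\mu_v\log\gamma_v\geq B\log\frac nT-h(t)-CB.
\]
\end{theo}

The proof is postponed to Section~\ref{sec_proof_den}. What matters is that the right-hand side contains the factor $\log(n/T)$, which can be made larger than any constant attached to $\mathbf a$.

\begin{prop}\label{prop_criterion}
Suppose that $\mathbf u:\N\to K^s$ reduces to $\mathbf a$. Then there is $c>0$ such that, for all large $n$, every nonzero $t\in K^s$ with $t\cdot\mathbf u(n)=0$ satisfies $h(t)\geq cn$.
\end{prop}

\begin{proof}
Let $\varepsilon$ and $Z$ be as in Definition~\ref{def_red}. Since $Z$ has density zero, we have $\sum_{m\in Z,\,m\leq x}1/m=o(\log x)$. So we may fix an integer $M\geq2$ such that
\begin{equation}\label{eq_M}
\log M>1+C+\frac{2\kappa}{\varepsilon}+2\kappa\sum_{m\in Z,\ m\leq2M}\frac1m.
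\end{equation}
Let $n$ be large in terms of $M$. Put $B=\lfloor n/(\kappa M)\rfloor$ and $T=\kappa B$, so that $M\leq n/T\leq2M$. We show that $t\cdot\mathbf u(n)=0$ implies $h(t)>B$, which gives the proposition with $c=1/(2\kappa M)$. Suppose on the contrary that $h(t)\leq B$. We bound the numbers $\gamma_v$, using the trivial estimate
\begin{equation}\label{eq_trivial}
\gamma_v\leq\max_{0\leq j<T}|n-j|_v^{-1}\leq n.
\end{equation}

\textbf{Small primes.} By \eqref{eq_trivial} and the prime number theorem, the places with $p\leq T/\varepsilon$ contribute at most $\pi(T/\varepsilon)\log n\leq2T/\varepsilon$ to $\sum\mu_v\log\gamma_v$.

\textbf{Large primes.} Let $p>T/\varepsilon$. As $n$ is large, $p$ is unramified in $K$ and $p>\sqrt n$. There is at most one $j\in[0,T)$ such that $p$ divides $n-j$. If there is none, then $\gamma_v=1$. Otherwise $n=mp+j$, with $1\leq m\leq2M$ and $j\leq\varepsilon p$. In that case $|n-j|_v=1/p$ and $\gamma_v\leq p$.

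Suppose that $m\notin Z$. Only finitely many values of $m$ occur, so the congruence of Definition~\ref{def_red} applies at $v$ once $n$ is large. It gives
\[
|t\cdot\mathbf a(j)|_v=\bigl|t\cdot(\mathbf a(j)-\lambda\mathbf u(n))\bigr|_v\leq|t|_v/p,
\]
and hence $\gamma_v=1$.

For a given $m\in Z$, the prime $p$ lies in the interval $((n-T)/m,\,n/m]$. By the prime number theorem, these primes contribute at most $2T/m$.

\textbf{Conclusion.} Theorem~\ref{theo_den} now yields
\[
B\log M-B-CB\leq\frac{2T}{\varepsilon}+2T\sum_{m\in Z,\ m\leq2M}\frac1m.
\]
After division by $B$, this contradicts \eqref{eq_M}.
\end{proof}

\section{A zero estimate}\label{sec_zero}

Let $A_i=\sum_{j\geq0}a_i(j)z^j$ and let $\cM\subset K((z))$ be the $K(z)$-span of all the series $\delta^kA_i$. It has finite dimension $\nu\geq1$. We choose a basis $F_1,\ldots,F_\nu$ among the $\delta^kA_i$ and we put
\[
\cF_e=\Bigl\{\sum_{l=1}^\nu R_lF_l:\ R_l\in K[z],\ \deg R_l\leq e\Bigr\}.
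\]
We fix the following data:
\begin{itemize}
\item an integer $N\geq1$ such that the coefficient of $z^j$ in each $A_i$ and each $F_l$ has absolute value at most $N_v^{j+1}$ at every place $v$;
\item a nonzero $Q\in\mathcal O_K[z]$ and an integer $q\geq\max(1,\deg Q)$ such that all the $QA_i$ and all the $Q\,\delta F_l$ belong to $\cF_q$;
\item an integer $c_0\geq1$ as in (4) of Remark~\ref{rem_known}, and $\kappa=(c_0+\nu+1)(3q+4)$.
\end{itemize}
We have $Q\,\delta\cF_e\subset\cF_{e+q}$. From the identity
\[
Q^{k+2}\delta^{k+1}A_i=Q\,\delta(Q^{k+1}\delta^kA_i)-(k+1)(\delta Q)\,Q^{k+1}\delta^kA_i
\]
we obtain, by induction on $k$,
\begin{equation}\label{eq_deriv}
Q^{k+1}\delta^kA_i\in\cF_{(k+1)q}.
\end{equation}

\begin{lemm}\label{lemm_exact}
For all large $n$, there are no nonzero $t\in K^s$ and no $Y=\sum_lY_lF_l\in\cM$ such that
\[
(\delta-n)Y=\sum_it_iA_i
\]
and such that the rational functions $Y_l$ have a pole of order at most $n/2$ at infinity.
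\end{lemm}

\begin{proof}
\textbf{First step.} We show that such a $Y$ lies in a finite-dimensional $K$-vector space $\cY$ which does not depend on $n$ or $t$.

Let $\alpha\in\PP^1(\overline K)$, with local parameter $\pi=z-\alpha$, or $\pi=1/z$ if $\alpha=\infty$. By (3) of Remark~\ref{rem_known}, the differential module $\cM$ is regular singular at $\alpha$. So there is a $\overline K[[\pi]]$-lattice $\cL_\alpha$ in $\cM\otimes\overline K((\pi))$ which is stable under $\pi\,d/d\pi$. After multiplying it by a power of $\pi$, we may assume that it contains the $A_i$. Let $\rho_\alpha$ be the endomorphism of $\cL_\alpha/\pi\cL_\alpha$ induced by $\pi\,d/d\pi$. If $\alpha\neq0,\infty$ and $Q(\alpha)\neq0$, we take the lattice spanned by the $F_l$, and then $\rho_\alpha=0$.

Suppose that $Y=\pi^{-k}W$, with $k\geq1$ and $W\in\cL_\alpha\setminus\pi\cL_\alpha$. Since $(\delta-n)Y\in\cL_\alpha$, the most polar term of $(\delta-n)Y$ must vanish. There are three cases.
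\begin{itemize}
\item If $\alpha\neq0,\infty$, this term is $\alpha\,\pi^{-k-1}(\rho_\alpha-k)W$. So $k$ is an eigenvalue of $\rho_\alpha$.
\item If $\alpha=0$, it is $\pi^{-k}(\rho_0-k-n)W$. So $k+n$ is an eigenvalue of $\rho_0$, which is impossible for large $n$.
\item If $\alpha=\infty$, it is $\pi^{-k}(k-n-\rho_\infty)W$. So $k-n$ is an eigenvalue of $\rho_\infty$. As $k\leq n/2+O(1)$, this is also impossible for large $n$.
\end{itemize}
Hence the poles of the $Y_l$ are bounded by a fixed divisor, which proves the claim.

\textbf{Second step.} Consider the space of sequences $(y(j))_{j\geq0}$ in $K$, modulo those of finite support. It is a torsion-free $K[X]$-module, where $X$ acts as multiplication by $j$. Let $\mathcal N$ be the submodule generated by $a_1,\ldots,a_s$ and by the coefficient sequences of the elements of $\cY$. It is finitely generated, hence free. The $a_i$ are independent, so the matrix of their coordinates in a basis of $\mathcal N$ has a nonzero minor $\Theta(X)$ of size $s$.

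If $Y=\sum_jy(j)z^j$, then $t\cdot\mathbf a(j)=(j-n)y(j)$ for all $j\geq0$. Thus the $a_i$ are linearly dependent in $\mathcal N/(X-n)\mathcal N$, and $\Theta(n)=0$. This fails for large $n$.
\end{proof}

Let $n$, $B$, $T=\kappa B\leq n/2$ and $t\neq0$ be as in Theorem~\ref{theo_den}. We set $e=(q+1)B$ and
\[
D=\sum_it_iA_i,\qquad G=\sum_{0\leq j<T}\frac{t\cdot\mathbf a(j)}{j-n}\,z^j.
\]
Then $(\delta-n)G\equiv D\bmod z^T$, and the choice of $\kappa$ gives
\begin{equation}\label{eq_kappa}
c_0(2e+q+1)<T,\qquad\nu(e+1)+B\leq T.
\end{equation}

\begin{prop}\label{prop_zero}
There is $n_0$, independent of $B$ and $t$, such that for $n\geq n_0$ the series
\[
z^kF_l\quad(0\leq k\leq e,\ 1\leq l\leq\nu),\qquad z^kQ^BG\quad(0\leq k<B)
\]
are linearly independent over $K$ modulo $z^T$.
\end{prop}

\begin{proof}
A nontrivial linear relation gives $R:=PG-H\equiv0\bmod z^T$, where $H\in\cF_e$, $P\in K[z]$ has degree at most $e$, and $(P,H)\neq(0,0)$. Shidlovskii's lemma and \eqref{eq_kappa} show that $P\neq0$.

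We eliminate $G$. Modulo $z^T$, we have
\[
0\equiv P\,(\delta-n)R-(\delta P)R\equiv P^2D-P\,(\delta-n)H+(\delta P)H.
\]
The product of the right-hand side by $Q$ belongs to $\cF_{2e+q}$. By Shidlovskii's lemma and \eqref{eq_kappa}, it is zero. This means that $Y=H/P$ satisfies $(\delta-n)Y=D$. The coordinates of $Y$ have a pole of order at most $e\leq T\leq n/2$ at infinity. For large $n$, this contradicts Lemma~\ref{lemm_exact}.
\end{proof}

\section{Proof of Theorem~\ref{theo_den}}\label{sec_proof_den}

Form the matrix whose columns consist of the first $T$ coefficients of the series in Proposition~\ref{prop_zero}. It has a nonzero maximal minor $\Delta\in K$, of size $\nu(e+1)+B\leq T$. At every place $v$, the entries of the columns $z^kF_l$ are bounded by $N_v^T$. We estimate the remaining $B$ columns.

Let $v$ be finite. Since $Q$ has integral coefficients, the entries of these columns are bounded by $\gamma_v|t|_vN_v^T$. Hence
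\begin{equation}\label{eq_finite}
|\Delta|_v\leq N_v^{T^2}\bigl(\gamma_v|t|_v\bigr)^B.
\end{equation}

Let $v$ be Archimedean. The identity
\[
\frac1{j-n}=-\sum_{i=0}^{B-1}\frac{j^i}{n^{i+1}}+\frac{(j/n)^B}{j-n}
\]
shows that
\[
G\equiv-\sum_{i=0}^{B-1}n^{-i-1}\delta^iD+n^{-B}\delta^BG\pmod{z^T}.
\]
By \eqref{eq_deriv}, the series $z^kQ^B\delta^iD$ belongs to $\cF_e$ for $0\leq i,k<B$. So $\Delta$ does not change if each column $z^kQ^BG$ is replaced by $n^{-B}z^kQ^B\delta^BG$. Let $L\geq1$ be a bound for the sum of the absolute values of the coefficients of $Q$ at all the Archimedean places. The entries of the new columns are at most $sL^B|t|_vN^T(T/n)^B$. Hence
\begin{equation}\label{eq_arch}
|\Delta|_v\leq T!\,N^{T^2}\bigl(sL^B|t|_v\bigr)^B(T/n)^{B^2}.
\end{equation}

We have $\sum_v\mu_v\log N_v=2\log N$ and $\log T!\leq T^2$. The product formula, together with \eqref{eq_finite} and \eqref{eq_arch}, gives
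\[
0\leq T^2(1+2\log N)+B^2\log(sL)+Bh(t)+B\sum_{v\nmid\infty}\mu_v\log\gamma_v-B^2\log\frac nT.
\]
Dividing by $B$, we obtain the theorem with any integer $C\geq\kappa^2(1+2\log N)+\log(sL)$. \qed

\section{The solutions of $\cR_\Phi$}\label{sec_sol}

Let $\Phi\in\Qb[x,x^{-1}]$ be nondegenerate of degree $r=r_0+r_\infty$, with critical values $\lambda_1,\ldots,\lambda_r$, and put $\vartheta=x\,d/dx$. Both $\Phi$ and $\vartheta\Phi$ have $r$ zeros in $\C^\times$, counted with multiplicity. By nondegeneracy, these zeros are simple. Let $\xi_1,\ldots,\xi_r$ be the zeros of $\Phi$.

Let $V$ be the space of linear forms on $\C[x,x^{-1}]$ that vanish on $\vartheta(\Phi H)$ for every Laurent polynomial $H$. An element $\ell$ of $V$ is determined by $\ell(1)$ and by $\ell\circ\vartheta$. The latter is an arbitrary linear form on $\C[x,x^{-1}]/(\Phi)$ vanishing on the constants. So $V$ has dimension $r$ and consists of the forms
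\begin{equation}\label{eq_ell}
\ell_b(F)=b_0[F]_0+\sum_{k\neq0}\frac{[F]_k}{k}\sum_{i=1}^rb_i\xi_i^k,\qquad b_1+\cdots+b_r=0.
\end{equation}

\begin{lemm}\label{lemm_prog}
If $\ell\in V$ is nonzero, then the sequence $\ell(\Phi^n)$ does not vanish identically on any infinite arithmetic progression.
\end{lemm}

\begin{proof}
For each $i$, choose a smooth path from $0$ to $\lambda_i$ which avoids the other critical values, ends radially, and stays in the disk $|\lambda|<|\lambda_i|$ until its end. Two of its lifts by $\Phi$ end at the critical point above $\lambda_i$. Together they form a path $\Gamma_i$ in $\C^\times$ whose ends are zeros of $\Phi$. So $\ell_i(F)=\int_{\Gamma_i}F\,dx/x$ defines an element of $V$. The critical point is simple, and Laplace's method gives
\[
\ell_i(\Phi^n)\sim\omega_i\lambda_i^nn^{-1/2},\qquad\omega_i\neq0.
\]

Let $\ell=\sum_ic_i\ell_i$ with the $c_i$ not all zero. Let $\Lambda$ be the largest $|\lambda_i|$ with $c_i\neq0$, and let $I$ be the set of $i$ with $c_i\neq0$ and $|\lambda_i|=\Lambda$. Then
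\[
n^{1/2}\Lambda^{-n}\ell(\Phi^n)=\sum_{i\in I}c_i\omega_i(\lambda_i/\Lambda)^n+o(1).
\]
No quotient of two critical values is a root of unity. Hence the mean of the squared modulus of the right-hand side along any arithmetic progression is $\sum_{i\in I}|c_i\omega_i|^2>0$. In particular the $\ell_i$ are linearly independent. So they form a basis of $V$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop_solutions}
The recurrence $\cR_\Phi$ has order $r$, and its solutions are the sequences $\ell_b(\Phi^n)$. A solution has algebraic values if and only if $b$ has algebraic coordinates.
\end{prop}

\begin{proof}
Let $E_k$ be the space of Laurent polynomials in $x$ over $\Qb(X)$ with exponents in $[-kr_0,kr_\infty]$. It has dimension $kr+1$. The map
\[
E_{r-1}\longrightarrow E_r,\qquad H\longmapsto(X+1)H\,\vartheta\Phi+\Phi\,\vartheta H
\]
is injective, as one sees on the terms of highest degree in $x$. So its cokernel has dimension $r$, and the classes of $1,\Phi,\ldots,\Phi^r$ are linearly dependent there. We clear denominators, put $X=n$ and multiply by $\Phi^n$. This gives an identity
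\[
\sum_{k=0}^rp_k(n)\Phi^{n+k}=\vartheta(\Phi^{n+1}H_n),
\]
with polynomials $p_k$ which are not all zero. Hence all the sequences $\ell(\Phi^n)$, $\ell\in V$, satisfy a common recurrence of order at most $r$.

We now show that $a(n)=[\Phi^n]_0$ satisfies no recurrence of order $\rho<r$. For small $z\neq0$, the residue theorem gives
\[
A(z):=\sum_{n\geq0}a(n)z^n=\frac1{2\pi i}\int_{|x|=1}\frac{dx}{x(1-z\Phi(x))}=-\sum_x\frac1{z\,\vartheta\Phi(x)},
\]
where $x$ runs over the $r_0$ solutions of $\Phi(x)=1/z$ in the unit disk. The monodromy group of the covering $\Phi$ is transitive and generated by transpositions, so it is the full symmetric group. Fix $i$. As $1\leq r_0<r$, some branch of $A$ near $1/\lambda_i$ involves exactly one of the two solutions that coalesce there. This branch is unbounded. Thus the analytic continuation of $A$ has $r$ singular points in $\C^\times$.

Suppose that $\sum_{k=0}^\rho\tilde p_k(n)a(n+k)=0$ for large $n$, with $\tilde p_\rho\neq0$. Put $a(n)=0$ for $n<0$. After multiplying the relation by a polynomial, we may assume that it holds for all $n\in\Z$. Then $A$ is annihilated by $\sum_kz^{\rho-k}\tilde p_k(\delta-k)$. The coefficient of the highest power of $\delta$ in this operator is a nonzero polynomial in $z$ of degree at most $\rho$. So $A$ has at most $\rho$ singular points in $\C^\times$, and $\rho\geq r$.

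The common recurrence is therefore $\cR_\Phi$, up to a factor. Its space of solutions has dimension $r$, and $\ell\mapsto(\ell(\Phi^n))_n$ is injective by Lemma~\ref{lemm_prog}. Finally, this linear isomorphism is defined over $\Qb$ by \eqref{eq_ell}.
\end{proof}

\section{Proofs of Theorems~\ref{theo_all} and \ref{theo_poly}}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{theo_poly}]
In both cases $a$ is globally bounded and holonomic, by (1) of Remark~\ref{rem_known}. The same is then true of $u_1,\ldots,u_s$. By Proposition~\ref{prop_criterion}, it is enough to show that $\mathbf u=(u_1,\ldots,u_s)$ reduces to itself.

By (2) of Remark~\ref{rem_known}, the set $Z$ of positive zeros of $a$ has density zero. Let $m\notin Z$ be a positive integer. Put $\eta=a(m)^p$ in case (a) and $\eta=a(m)$ in case (b). For almost every $\pp$, the number $\eta$ is a unit at $\pp$ and
\begin{equation}\label{eq_lucas}
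a(mp+j)\equiv\eta\,a(j)\bmod\pp\qquad\text{for }0\leq j\leq2\varepsilon p,
\end{equation}
where $\varepsilon>0$ does not depend on $m$ or $\pp$. This is Lemma~\ref{lemm_cartier} in case (a), and the Lucas property in case (b). Let $g$ be the common degree of the $P_i$. If $k\leq\varepsilon p$ and the $P_i$ are $\pp$-integral, then $\mathbf u(mp+j)\equiv\eta^g\mathbf u(j)\bmod\pp$ for $0\leq j\leq\varepsilon p$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_all}]
(2). By Proposition~\ref{prop_solutions}, we may assume that $u(n)=\ell_b(\Phi^n)$ for all $n\geq0$, with $b$ nonzero and algebraic. We enlarge $K$ so that it is Galois over $\Q$ and contains the $b_i$, the $\xi_i$ and the coefficients of $\Phi$. Let $a(n)=[\Phi^n]_0$, and put
\[
\mathbf u(n)=(u(n),\ldots,u(n+r-1)),\qquad\mathbf a(n)=(a(n),\ldots,a(n+r-1)).
\]
The components of $\mathbf a$ are globally bounded and holonomic. They are independent because $\cR_\Phi$ has order $r$. By Proposition~\ref{prop_criterion}, it is enough to show that $\mathbf u$ reduces to $\mathbf a$.

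If $b_1=\cdots=b_r=0$, then $u=b_0a$. By Lemma~\ref{lemm_prog}, the sequence $a$ satisfies the hypotheses of Theorem~\ref{theo_poly}, and the claim follows from \eqref{eq_lucas}.

Suppose now that some $b_i$ with $i\geq1$ is nonzero. For $\sigma\in\mathrm{Gal}(K/\Q)$, let $u_\sigma$ be the solution of $\cR_\Phi$ attached to $(0,\sigma^{-1}(b_1),\ldots,\sigma^{-1}(b_r))$ by \eqref{eq_ell}. Let $Z$ be the set of positive integers at which some $u_\sigma$ vanishes. By Lemma~\ref{lemm_prog} and (2) of Remark~\ref{rem_known}, it has density zero.

Fix a positive integer $m\notin Z$. Let $\pp$ be an unramified prime ideal with $p>r(m+1)$, at which the $b_i$, the $\xi_i^{\pm1}$ and the coefficients of $\Phi$ are integral. Let $\sigma$ be its Frobenius element. Let $0\leq j<p/r$ and $n=mp+j$. The exponents of $\Phi^n$ have absolute value less than $p^2$. So $p\,u(n)$ is $\pp$-integral, and modulo $\pp$ only the nonzero exponents divisible by $p$ contribute to it. By Lemma~\ref{lemm_cartier},
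\begin{align*}
p\,u(mp+j)&\equiv\sum_{k\neq0}\frac{[\Phi^{mp+j}]_{pk}}{k}\sum_{i=1}^rb_i\xi_i^{pk}\\
&\equiv a(j)\sum_{k\neq0}\frac{\sigma([\Phi^m]_k)}{k}\sum_{i=1}^rb_i\sigma(\xi_i)^k
=\sigma(u_\sigma(m))\,a(j)\pmod\pp.
\end{align*}
The finitely many numbers $\sigma(u_\sigma(m))$ are nonzero, so they are units at almost every $\pp$. Thus $\mathbf u$ reduces to $\mathbf a$, with $\varepsilon=1/(2r)$ and $\lambda=p/\sigma(u_\sigma(m))$.

(1). If $u$ has algebraic values, then they lie in a number field by Proposition~\ref{prop_solutions}, and we apply (2) with $t=(1,0,\ldots,0)$. In general, the same proposition allows us to write $u=\sum_l\omega_lu_l$, where the complex numbers $\omega_l$ are linearly independent over $\Qb$ and the $u_l$ are nonzero solutions with algebraic values. Every large zero of $u$ is then a zero of $u_1$.
\end{proof}

\end{document}
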